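# Accuracy versus running time for stochastic blockmodels with many classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the accuracy with which a stochastic blockmodel can be estimated depends on the computation spent, over the whole range from polynomial time to exhaustive search. For networks with $N$ nodes, classes of at least $N/K$ nodes and edge probabilities at most $d/N$, we construct estimators that run in time $N^{O(T)}$ and whose normalized mean squared error is, up to logarithmic factors,
$$
\min\Big[1,\ \frac1d\Big\{\frac{K^2}{N}+\min\Big(K,\ K^{1/2}+\frac{N^{1/2}}{T^{1/2}},\ \frac NT\Big)\Big\}\Big].
$$
We prove a matching lower bound for polynomial estimators of degree $T$, for every $T$ up to $N$. The rate reveals a transition at $d=K^{1/2}$, far below the Kesten–Stigum threshold, at which the cost of consistent estimation drops from about $\exp(N/d)$ to about $\exp(N/d^2)$. One of the estimators comes within one unit of the maximum blockmodel log-likelihood on every network, and satisfies an oracle inequality for arbitrary independent Bernoulli data.

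## 1. Introduction

Large networks often contain many small groups of similar nodes. The stochastic blockmodel of Holland et al. (1983) describes such a network by assigning its $N$ nodes to $K$ classes and letting edge probabilities depend only on class membership. Choi et al. (2012) showed that maximum likelihood fitting remains consistent with $K$ as large as $N^{1/2}$ and an average degree that is only poly-logarithmic. They also noted that exact maximization is intractable, whereas the guarantees for spectral clustering (Rohe et al., 2011) required far denser networks. The statistical side of this contrast is now settled (Gao et al., 2015; Klopp et al., 2017). What remains is to say how much computation is needed at each density and for each level of accuracy.

Here we answer this question, up to logarithmic factors, with explicit algorithms and with lower bounds for polynomial estimators. Take $K\le N^{1/2}$ and edge probabilities at most $d/N$. Spectral methods are consistent once $d$ exceeds $K$. We show that time of about $\exp(N/d^2)$ suffices when $K^{1/2}\ll d\ll K$, and time of about $\exp(N/d)$ when $d\ll K^{1/2}$. Polynomials need degree of about $N/d^2$ and $N/d$ in these two ranges. In particular, at the densities considered by Choi et al. (2012), polynomials of nearly linear degree can fail where maximum likelihood succeeds.

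Polynomials of degree $T$ are a standard proxy for algorithms that run in time $N^{O(T)}$ (Hopkins, 2018; Schramm & Wein, 2022). This correspondence is a heuristic with known exceptions (Buhai et al., 2025). Our lower bounds are unconditional statements about polynomials, and we do not claim them for all algorithms.

The closest earlier results concern the rate $K/d$ of singular value thresholding (Chatterjee, 2015; Xu, 2018). For dense networks with $K\le N^{1/2}$, Luo & Gao (2024) bounded the risk of polynomials of degree $T$ below by a multiple of $K/(NT^4)$. Chin et al. (2025) removed the factor $T^4$ for $K\le N^{1/2-\epsilon}$ and $T$ up to a small power of $N$. Carpentier et al. (2025) studied polynomial-time recovery with more than $N^{1/2}$ classes. These results do not determine what larger budgets achieve. Such trade-offs are known for sparse and tensor principal component analysis (Ding et al., 2024; Wein et al., 2019). The exponent $N/d$ also appears in approximation schemes for constraint satisfaction over a fixed alphabet (Fotakis et al., 2016), whereas here the alphabet grows and the constraint, an array of $K^2$ probabilities, is unknown.

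## 2. Statement of results

### 2.1. Problem formulation and definitions

Let $A$ be the adjacency matrix of a simple undirected graph whose entries $A_{ij}$ $(i<j)$ are independent $\operatorname{Bernoulli}(P_{ij})$ variables. The matrix $P$ is a $K$-class blockmodel if $P_{ij}=\theta_{z_iz_j}$ for some symmetric $\theta\in[0,1]^{K\times K}$ and some $z\in\{1,\dots,K\}^N$. The log-likelihood of a symmetric matrix $Q$ is
$$
L(A;Q)=\sum_{i<j}\{A_{ij}\log Q_{ij}+(1-A_{ij})\log(1-Q_{ij})\}.
$$
We write $D(p\,\|\,q)$ for the Kullback–Leibler divergence between Bernoulli laws, and $H^2(p,q)=(\sqrt p-\sqrt q)^2+(\sqrt{1-p}-\sqrt{1-q})^2$.

Fix $\rho\in[1/N,1]$ and put $d=N\rho$. Let $\mathcal P(K,\rho)$ be the set of blockmodels with entries in $[0,\rho]$ whose nonempty classes all have at least $N/K$ members. Up to a constant factor in $K$, this is the class-size condition (i) of Choi et al. (2012). No separation between classes is assumed. The loss is
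$$
\operatorname{err}(\hat P,P)=\binom N2^{-1}\rho^{-2}\sum_{i<j}(\hat P_{ij}-P_{ij})^2,
$$
and the rate to be established is
$$
r(T)=\min\Big\{1,\frac{K^2/N+\psi(T)}{d}\Big\},\qquad
\psi(T)=\min\big\{K,\ K^{1/2}+(N/T)^{1/2},\ N/T\big\}. \tag{1}
$$

An estimator has degree $T$ if each $\hat P_{ij}$ is a polynomial of degree at most $T$ in the entries of $A$. Throughout, $K$ and $T$ are integers in $[1,N]$, $N$ exceeds an absolute constant, and $c$ and $C$ denote positive absolute constants that may change from line to line. Running times count arithmetic operations.

### 2.2. Fitting independent Bernoulli trials within a time budget

Both of our algorithms use a classical property of greedy selection (Nemhauser et al., 1978). Suppose that each of finitely many items carries a cost. A *move* offers new costs to some of the items, and an item accepts its offer if that lowers its cost. A *greedy step* applies the available move that lowers the total most.

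**Lemma 1.** *Suppose that the items can be divided among at most $M$ moves so that the costs offered to them total $C_*$, and that the initial total is at most $C_*+N^3$. After $\lceil5M\log N\rceil$ greedy steps the total is at most $C_*+N^{-2}$.*

Indeed, when the total is $C_*+x$ with $x>0$, the reductions that these moves would achieve separately sum to at least $x$. A greedy step therefore leaves an excess of at most $(1-1/M)x$.

**Theorem 1.** *Given $K$ and $T$, one can compute in time $N^{O(T)}$ a matrix $\hat P$ such that, for every graph $A$,*
$$
L(A;\hat P)\ge\max_QL(A;Q)-1, \tag{2}
$$
*where $Q$ ranges over all $K$-class blockmodels. For independent $\operatorname{Bernoulli}(P_{ij})$ data with arbitrary $P$,*
$$
E\sum_{i<j}H^2(\hat P_{ij},P_{ij})\le\min_Q\sum_{i<j}D(P_{ij}\,\|\,Q_{ij})+C\Big(\frac{N^2}{T}+K^2\Big)\log^3N. \tag{3}
$$

The proof, given in the Appendix, applies Lemma 1 twice: first to the rows of a strip of $T$ columns, and then to the strips. The output need not be a $K$-class blockmodel, but it has a short description, so that (3) follows from (2) by the argument of Barron & Cover (1991).

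### 2.3. Fitting a correctly specified blockmodel

Theorem 1 accounts for the term $N/T$ in (1), and the spectral method for the term $K$. The middle term requires a different algorithm.

**Theorem 2.** *Given $K$, $\rho$ and $T$, there is a randomized estimator with entries in $[0,\rho]$, computable in time $N^{O(T)}$, such that*
$$
\sup_{P\in\mathcal P(K,\rho)}E\operatorname{err}(\hat P,P)\le C\,r(T)\log^4N .
$$

The additional algorithm treats the average of any $t$ rows of $A$ as a candidate class centre. Such an average has squared error of order $\rho N/t$, but after a bias correction, distances to different centres can be compared to within about $\rho(N/t)^{1/2}$. A class may have only $N/K$ members, so the gain stops at $t\approx N/K$. This is the origin of the term $K^{1/2}$.

Theorem 2 also yields class assignments. Suppose that rows of $P$ from different classes are at squared distance at least $\gamma N\rho^2$, and that the number of classes is known. A constant-factor $K$-means approximation (Kanungo et al., 2004) applied to the rows of $\hat P$ gives $\tilde P$ with $\|\tilde P-P\|_F\le C\|\hat P-P\|_F$. Nodes with $\|\tilde P_i-P_i\|^2<\gamma N\rho^2/4$ that share an estimated class also share a true class. The expected fraction of misclassified nodes, in the sense of Choi et al. (2012), is therefore at most $C\gamma^{-1}r(T)\log^4N$.

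### 2.4. Limits of polynomial estimators

Divide the nodes into sets $I$ and $J$ of sizes $\lfloor N/2\rfloor$ and $\lceil N/2\rceil$, and let $k=2^\nu$. Give each node three independent uniform attributes: a vector $w_i\in\mathbb F_2^\nu$, a sign $\epsilon_i\in\{-1,1\}$ and an activity $\xi_i\in\{0,1\}$. With $p=\rho/2$, set
$$
P_{ij}=p(1+\eta\,\xi_i\xi_j\chi_{ij}),\qquad \chi_{ij}=\epsilon_i\epsilon_j(-1)^{\langle w_i,w_j\rangle}\qquad(i\in I,\ j\in J), \tag{4}
$$
and $P_{ij}=p$ within $I$ and within $J$. This is a blockmodel with $4k+1$ classes, one of which consists of the inactive nodes. We parameterize it by $s=N\eta^2p/(1-p)$, so that $s/d\le\eta^2\le2s/d$.

**Theorem 3.** *Let $1\le s\le d/2$, and suppose that either*

*(i) $s\le c\min\{K,(N/T)^{1/2}\}$, or*

*(ii) $s\log^2N\le\min(K^{1/2},N^{1/3},N/T)$.*

*Then $k$ can be chosen so that model (4) belongs to $\mathcal P(K,\rho)$ with probability at least $1-N^{-2}$, and every estimator of degree $T$ satisfies*
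$$
E\operatorname{err}(\hat P,P)\ge s/(50d).
$$

The expectation includes the attributes, and the estimator may depend on the parameters of (4). The proof uses a dual certificate of the kind introduced by Sohn & Wein (2025) for the planted submatrix problem. The main difficulty is to pass degree $N/s^2$, where an unconditional calculation is spoilt by the rare event that some class is very large. Conditioning removes such events in testing problems (Bandeira et al., 2022). We make it compatible with the certificate by imposing it on the attributes of inactive nodes as well, although these have no effect on the data.

**Corollary 1.** *For $8\le K\le N$ and all $\rho$ and $T$, there is a law on blockmodels with entries in $[0,\rho]$, giving probability at least $1-N^{-2}$ to $\mathcal P(K,\rho)$, under which every estimator of degree $T$ has $E\operatorname{err}(\hat P,P)\ge c\,r(T)/\log^2N$.*

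Under any such law the estimator of Theorem 2 has risk at most $Cr(T)\log^4N$, since its loss is at most one. The two bounds therefore agree up to logarithmic factors. Model (4) spreads the difference between two classes over all columns, so it need not satisfy the separation condition (ii) of Choi et al. (2012).

## 3. Numerical illustration

The values in this section are consequences of the theorems; no simulation is involved. For $K\le N^{1/2}$ the rate passes through four phases.

| Range of $T$ | $[1,\,N/K^2]$ | $[N/K^2,\,N/K]$ | $[N/K,\,N/K^{1/2}]$ | $[N/K^{1/2},\,N]$ |
|---|---|---|---|---|
| Order of $\psi(T)$ | $K$ | $(N/T)^{1/2}$ | $K^{1/2}$ | $N/T$ |

The first phase is the spectral rate. The third is a second plateau on which further computation brings no gain. The last ends, up to a logarithm, at the minimax rate $(K^2/N+\log K)/d$.

Now let $K=\lfloor N^\kappa\rfloor$ and $d=N^\delta$, with $0<\kappa<1$ and $\max(0,2\kappa-1)<\delta\le1$, so that consistent estimation is statistically possible. Put
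$$
\tau=\begin{cases}1-\delta,&\delta<\kappa/2,\\ 1-2\delta,&\kappa/2<\delta<\min(\kappa,1/2),\\ 0,&\delta>\min(\kappa,1/2).\end{cases}
$$
By Theorem 2, time $\exp(N^{\tau'})$ suffices for consistency whenever $\tau'>\tau$. By Theorem 3 with $s=d/2$, polynomials of degree $N^{\tau'}$ with $0\le\tau'<\tau$ have risk at least $1/100$ under (4). For $K=N^{1/2}$, raising $d$ from $N^{0.24}$ to $N^{0.26}$ thus lowers $\tau$ from $0.76$ to $0.48$. For $K=N^{1/2}$ and $d=\log^4N$, the example of Choi et al. (2012), polynomials of degree $N/\log^6N$ are inconsistent.

## Appendix

Write $\ell=\log N$, and $x\lesssim y$ for $x\le Cy$. Besides the Chernoff and Hoeffding bounds, we use the following standard facts; see Boucheron et al. (2013) and, for (d), Rudelson & Vershynin (2013).

(a) If independent $X_j$ satisfy $\sum_jE|X_j|^q\le q!\,vb^{q-2}/2$ for all integers $q\ge2$, then $|\sum_j(X_j-EX_j)|\le(2vu)^{1/2}+bu$ except with probability $2e^{-u}$. The hypothesis holds if $|X_j|\le b$ and $\sum_jEX_j^2\le v$.

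(b) A sum of independent Bernoulli variables with mean at most $x/6$ exceeds $x$ with probability at most $2^{-x}$.

(c) If adapted $X_j\in[0,b]$ have conditional means summing to at most $v$, then $\sum_jX_j\le2v+bu$ except with probability $e^{-u}$. This follows from $e^x\le1+2x$ on $[0,1]$.

(d) For a vector $\sigma$ of independent uniform signs and a matrix $M$ with zero diagonal, $|\sigma^{\mathrm T}M\sigma|\lesssim u^{1/2}\|M\|_F+u\|M\|_{\mathrm{op}}$ except with probability $2e^{-u}$.

(e) A convex 1-Lipschitz function of $\sigma$ exceeds its median by more than $Cu^{1/2}$ with probability at most $2e^{-u}$.

### Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Let $\lambda(a,q)=-a\log q-(1-a)\log(1-q)$, and give a matrix $Q$, not necessarily symmetric, the cost $\sum_{i\ne j}\lambda(A_{ij},Q_{ij})$. Let $\mathcal G=\{1,\dots,N^3-1\}/N^3$. Matrices with entries in $\mathcal G$ have cost in $[0,N^3]$.

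For every $q\in[0,1]$ there is $q'\in\mathcal G$ with $q'\ge(1-3N^{-3})q$ and $1-q'\ge(1-3N^{-3})(1-q)$. Rounding a maximum likelihood fit therefore gives a $K$-class blockmodel $Q^*$ with entries in $\mathcal G$ and cost
$$
C_*\le-2\max_QL(A;Q)+6/N .
$$

Put $k=\lceil KT/N\rceil\le T$. A *strip* is a set $J$ of at most $T$ columns together with a labelling $y:J\to\{1,\dots,k\}$. For each strip, apply Lemma 1 with the rows as items and $M=K$, starting from a constant matrix with entries in $\mathcal G$. The moves are the vectors $g\in\mathcal G^k$, and $g$ offers row $i$ the entries $(g_{y_j})_{j\in J}$ at cost $\sum_{j\in J\setminus\{i\}}\lambda(A_{ij},g_{y_j})$. This produces a fit to the columns $J$. If $y$ identifies their classes under $Q^*$, the fit costs at most $N^{-2}$ more than $Q^*$ does on these columns.

Now take the columns as items, again starting from a constant matrix, and let each strip offer its fit to its columns. Order the nodes by their class under $Q^*$, and cut after every $T$th node and after every $k$th class. This divides the columns into at most $N/T+K/k+1\le3N/T$ strips, whose fits cost at most $C_*+3/N$ in total. Lemma 1 with $M=3N/T$ yields a matrix $\tilde Q$ of cost at most $C_*+4/N$. Since $\lambda$ is convex in $q$, the matrix $\hat P=(\tilde Q+\tilde Q^{\mathrm T})/2$ satisfies (2). There are $N^{O(T)}$ strips and $N^{O(T)}$ vectors $g$, which gives the running time.

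Each selected fit is an $N\times k$ array with $O(K\ell)$ distinct rows in $\mathcal G^k$, and so has description length $O(Kk\ell^2+N\ell)$. The matrix $\tilde Q$ is determined by $O(N\ell/T)$ such arrays and, for each of its columns, the array column that it copies. Hence $\hat P$ lies in a set $\mathcal Q$ that does not depend on $A$ and satisfies $\log|\mathcal Q|\lesssim(N^2/T+K^2)\ell^3$.

Write $\mathcal H(Q)=\sum_{i<j}H^2(Q_{ij},P_{ij})$. For fixed $Q$,
$$
E\exp[\{L(A;Q)-L(A;P)\}/2]=\prod_{i<j}\{1-H^2(Q_{ij},P_{ij})/2\}\le e^{-\mathcal H(Q)/2}.
$$
Summing over $\mathcal Q$ gives $E\exp[\{L(A;\hat P)-L(A;P)+\mathcal H(\hat P)\}/2]\le|\mathcal Q|$. By Jensen's inequality, $E\mathcal H(\hat P)\le2\log|\mathcal Q|+E\{L(A;P)-L(A;\hat P)\}$. Together with (2), this proves (3). ∎

*Proof of Theorem 2.* We give one estimator for each term of $\psi(T)$ and use the one whose term is smallest. All estimates are truncated to $[0,\rho]$, so the loss is at most one.

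For the term $K$, set $P_{ii}=\theta_{z_iz_i}$, so that $P$ has rank at most $K$. A best rank-$K$ approximation to $A$ is within squared Frobenius distance $8K\|A-P\|_{\mathrm{op}}^2$ of $P$. The matrix Bernstein inequality (Tropp, 2012) gives $E\|A-P\|_{\mathrm{op}}^2\lesssim d\ell+\ell^2$, so the risk is $O(K\ell^2/d)$.

For the term $N/T$, use (3) and the inequality $\{\min(q,\rho)-p\}^2\le4\rho H^2(q,p)$, valid for $p\le\rho$.

For the middle term we may assume that $N/K\ge C_0\ell$ for a large constant $C_0$, since otherwise $r(T)\ell^4\gtrsim1$. Put
$$
t=\min\{T,\lfloor N/(6K)\rfloor\},\qquad s=(N/t)^{1/2}\lesssim K^{1/2}+(N/T)^{1/2}.
$$
We seek risk $O\{(s+K^2/N)\ell^4/d\}$, so we may also assume that $s\le d$.

**Lemma 2.** *Let $I$, $J$ and $V$ be disjoint sets of nodes such that every class has at least $\max(t,2)$ members in $V$. In time $N^{O(t)}$ one can partition $I$ into at most $6K\ell$ parts so that, with probability at least $1-N^{-4}$, the operator $\Pi_I$ that averages over parts satisfies*
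$$
\|P_{IJ}-\Pi_IP_{IJ}\|_F^2\lesssim N\rho s\ell^3 .
$$

Assign each node independently and uniformly to $I$, $J$ or $V$. By the Chernoff bound, the hypothesis of Lemma 2 fails with probability at most $N^{-4}$. Apply the lemma, and apply it again with $I$ and $J$ exchanged. Then
$$
\|P_{IJ}-\Pi_IP_{IJ}\Pi_J\|_F^2\le\|P_{IJ}-\Pi_IP_{IJ}\|_F^2+\|P_{IJ}-P_{IJ}\Pi_J\|_F^2\lesssim N\rho s\ell^3 .
$$

Estimate $P_{IJ}$ by the truncated block averages of $A$. Theorem 1 of Choi et al. (2012) states that, with probability at least $1-\delta$ and for all partitions into $K'$ classes, the block sizes $n_{ab}$, block averages $\hat\theta_{ab}$ and their means $\bar\theta_{ab}$ satisfy
$$
\sum_{a\le b}n_{ab}D(\hat\theta_{ab}\,\|\,\bar\theta_{ab})<N\log K'+(K'^2+K')\log(N/K'+1)+\log(1/\delta).
$$
Take $K'=O(K\ell)$ and $\delta=N^{-4}$, and use $\{\min(q,\rho)-p\}^2\le2\rho D(q\,\|\,p)$ for $p\le\rho$. The total squared error on $I\times J$ is then $O\{\rho(Ns+K^2)\ell^3\}$.

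Repeat with $\lceil20\ell\rceil$ independent splits, and estimate each pair from the first split that places one of its nodes in $I$ and the other in $J$. With probability at least $1-N^{-2}$, every pair is covered and all the bounds hold. Summing over the splits gives the required risk. ∎

*Proof of Lemma 2.* All rows are restricted to the columns $J$. Each probabilistic assertion below fails with probability at most $N^{-5}$. The assumption $s\le d$ gives $1/t\le\rho s$.

*Step 1: row norms.* We use a neighbour search of the type in Zhang et al. (2017) and Bunea et al. (2020). By (a), for all distinct $i,l\in V$,
$$
|\langle A_i,A_l\rangle-\langle P_i,P_l\rangle|\le\omega:=C\{\rho(N\ell)^{1/2}+\ell\}.
$$
For $i\in V$, let $i'\in V\setminus\{i\}$ minimize $\max_{l\in V\setminus\{i,i'\}}|\langle A_i-A_{i'},A_l\rangle|$, and put $g_i=\langle A_i,A_{i'}\rangle$. The minimum is at most $2\omega$, because $i$ has a classmate in $V$. If $i'$ is not a classmate of $i$, taking $l$ to be one shows that $|\langle P_i-P_{i'},P_i\rangle|\le4\omega$. In either case
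$$
\big|g_i-\|P_i\|^2\big|\le5\omega\lesssim t\rho s\ell. \tag{5}
$$

*Step 2: candidate centres.* For $S\subseteq V$ with $|S|=t$, let $x_j=\sum_{i\in S}A_{ij}$ and
$$
c_S=\frac1t\sum_{i\in S}A_i,\qquad \mu_S=\frac1t\sum_{i\in S}P_i,\qquad b_S=\frac1{t^2}\Big\{\sum_{j\in J}x_j(x_j-1)+\sum_{i\in S}g_i\Big\}.
$$
Call $S$ *admissible* if $\max_jx_j\le h:=30\ell(1+t\rho)$. Note that $h\le60t\rho s\ell$, and that $\operatorname{pr}(x_j>h)\le N^{-20}$ by (b). Fix one $t$-subset of each class in $V$; all of these are admissible.

With $E_{ij}=A_{ij}-P_{ij}$, put
$$
\zeta_j=(x_j-Ex_j)^2-x_j+\sum_{i\in S}P_{ij}^2=\sum_{i,l\in S,\ i\ne l}E_{ij}E_{lj}-2\sum_{i\in S}P_{ij}E_{ij}.
$$
These variables are independent and centred, with variance at most $v=6t^2\rho^2$, and $v\ge1/N$. Moreover,
$$
t^2\{b_S-2\langle\mu_S,c_S\rangle+\|\mu_S\|^2\}=\sum_j\zeta_j+\sum_{i\in S}(g_i-\|P_i\|^2). \tag{6}
$$

Let $\zeta_j'=\zeta_j1\{x_j\le h\}$. By the Cauchy–Schwarz inequality, $|E\zeta_j'|\le v^{1/2}N^{-10}$. When $x_j\le h$, we have $|x_j-Ex_j|\le h$ and $|\zeta_j|\le(x_j-Ex_j)^2+h$. Bernstein's inequality gives $\operatorname{pr}(|x_j-Ex_j|\ge y)\le2e^{-y^2/h}$ for $y\le h$. Hence $\operatorname{pr}(|\zeta_j'|>y)\le6e^{-y/h}$ for all $y>0$. Splitting at $|\zeta_j'|=20\ell h$ and using Cauchy–Schwarz again, we obtain for $q\ge2$
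$$
E|\zeta_j'|^q\le v(20\ell h)^{q-2}+6\,q!\,(2h)^qN^{-10}\le q!\,v(20\ell h)^{q-2}.
$$
Apply (a) with $u=Ct\ell$ and take a union bound over $S$. This gives
$$
\Big|\sum_j\zeta_j'\Big|\lesssim t\rho(Nt\ell)^{1/2}+ht\ell^2\lesssim t^2\rho s\ell^3 .
$$
By (5) and (6), every admissible $S$ therefore satisfies
$$
\big|b_S-2\langle\mu_S,c_S\rangle+\|\mu_S\|^2\big|\lesssim\rho s\ell^3. \tag{7}
$$

All degrees are $O(d\ell)$ and $g_i\ge0$, so $\|c_S\|^2-b_S\le t^{-2}\sum_jx_j\lesssim\rho s^2\ell$. With (7), this gives
$$
\|c_S-\mu_S\|^2\lesssim\rho s^2\ell^3. \tag{8}
$$

For $i\in I$, the variable $\langle P_i-\mu_S,c_S-\mu_S\rangle$ is a sum of independent centred terms bounded by $\rho/t$, with total variance at most $\rho\|P_i-\mu_S\|^2/t$. By (a) with $u=Ct\ell$, its absolute value is at most $\|P_i-\mu_S\|^2/4+C\rho\ell$, simultaneously for all $i$ and $S$. Now
$$
\begin{aligned}
F_i(S)&:=b_S-2\langle P_i,c_S\rangle+\|P_i\|^2\\
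&=\|P_i-\mu_S\|^2-2\langle P_i-\mu_S,c_S-\mu_S\rangle+\{b_S-2\langle\mu_S,c_S\rangle+\|\mu_S\|^2\},
\end{aligned}
$$
and so for admissible $S$,
$$
\big|F_i(S)-\|P_i-\mu_S\|^2\big|\le\tfrac12\|P_i-\mu_S\|^2+C\rho s\ell^3. \tag{9}
$$

*Step 3: assignment.* Apply Lemma 1 with items $I$ and $M=K$. Each admissible $S$ offers node $i$ the cost $b_S-2\langle A_i,c_S\rangle$, which lies in $[-2N,N]$. Start with all nodes assigned to one admissible set. The result is an assignment $i\mapsto S_i$ with at most $6K\ell$ values, and this defines the partition.

Let $S_i^*$ be the fixed subset of the class of $i$, so that $\mu_{S_i^*}=P_i$. By Lemma 1,
$$
\sum_iF_i(S_i)\le\sum_iF_i(S_i^*)+2\sum_i\langle A_i-P_i,c_{S_i}-c_{S_i^*}\rangle+N^{-2}. \tag{10}
$$
Put $R=\sum_i\|P_i-\mu_{S_i}\|^2$. Condition on $A_{VJ}$, which determines the candidates and is independent of $A_{IJ}$. Since $Kt\le N$, the number of possible assignments is at most $N^{6Kt\ell}(6K\ell)^N\le\exp(CN\ell^2)$. For each of them, the last sum in (10) has independent terms bounded by $h/t$, and by (8) its variance is $O\{\rho(R+N\rho s^2\ell^3)\}$. By (a) and a union bound, that sum is at most
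$$
C\{N\rho\ell^2(R+N\rho s^2\ell^3)\}^{1/2}+CN\ell^2h/t\le R/8+CN\rho s\ell^3 .
$$
Substituting this and (9) into (10) gives $R/2\le R/4+CN\rho s\ell^3$. Finally, $\|P_{IJ}-\Pi_IP_{IJ}\|_F^2\le R$, because averages minimize squared error within each part. ∎

### Proofs of Theorem 3 and Corollary 1

*Proof of Theorem 3.* In case (i), let $k$ be the power of two in $[800s,1600s)$ and let $G$ be the sure event. In case (ii), let $k$ be the power of two in $[s^2\ell^2,2s^2\ell^2)$ and put $b=6N/k$. Let $G$ then be the event that no vector occurs more than $b$ times among $w_1,\dots,w_N$, counting inactive nodes.

In both cases $800s\le k\le\min(K/20,N^{2/3})$, provided that $c$ is small. Every class has binomial size with mean at least $N/(9k)$, so the Chernoff bound gives the assertion about $\mathcal P(K,\rho)$. In case (ii), $b\ge6N^{1/3}$, and $\operatorname{pr}(G^c)\le k2^{-b}$ by (b).

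Fix $e_0=(i_0,j_0)\in I\times J$ and let $x=\xi_{i_0}\xi_{j_0}\chi_{e_0}$, so that $Ex^2=1/4$. We show that every polynomial $g$ of degree at most $T$ satisfies
$$
|E(xg)|\le(Eg^2)^{1/2}/4. \tag{11}
$$
This implies $E(g-x)^2\ge3/16$. At least half of all pairs lie in $I\times J$, so the risk is then at least $(1/2)(\eta^2/4)(3/16)\ge s/(50d)$.

Entries of $A$ within $I$ or within $J$ are independent of everything else and may be averaged out of $g$. For $e=(i,j)\in I\times J$, put $Y_e=(A_e-p)/\{p(1-p)\}^{1/2}$. Given the attributes, the $Y_e$ are independent with means $X_e=\mu\xi_i\xi_j\chi_e$, where $\mu^2=s/N\in[1/N,1]$. If $e$ has an inactive endpoint, then $Y_e$ has mean zero and variance one. The polynomial $g$ is a linear combination of the monomials $Y^\beta=\prod_{e\in\beta}Y_e$ over edge sets with $|\beta|\le T$.

*Step 1: the certificate.* Let $O$ be the set of inactive nodes. Let $\mathcal F$ be generated by all the activities and by the attributes of the active nodes. Let $\mathcal A$ be the collection of edge sets $\alpha\subseteq I\times J$ with $|\alpha|\le T$ such that $\alpha\cup\{e_0\}$ is connected, and write $V(\alpha)$ for the node set of $\alpha\cup\{e_0\}$. Define
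$$
\phi=\sum_{\alpha\in\mathcal A}\mu^{|\alpha|}c_\alpha Y^\alpha,\qquad c_\alpha=1\{V(\alpha)\subseteq O\}\,E(\chi_{e_0}\chi^\alpha1_G\mid\mathcal F).
$$

Fix $\beta$ with $|\beta|\le T$. If $V(\alpha)\subseteq O$, then $E(Y^\alpha Y^\beta\mid\mathcal F)$ vanishes unless the edges of $\beta$ that meet $V(\alpha)$ are exactly those of $\alpha$. Just one $\alpha\in\mathcal A$ has this property, namely the part of $\beta$ in the component of $\beta\cup\{e_0\}$ that contains $e_0$. For that $\alpha$, the conditional expectation equals the $\mathcal F$-measurable variable $X^{\beta\setminus\alpha}$. Hence
$$
E(\phi Y^\beta)=\mu^{|\alpha|}E\Big\{\prod_{i\in V(\alpha)}(1-\xi_i)\;\chi_{e_0}\chi^\alpha1_GX^{\beta\setminus\alpha}\Big\}.
$$
The activities on $V(\alpha)$ are independent of the other factors, so each $1-\xi_i$ may be replaced by $\xi_i$. The right side then equals $E(x1_GX^\beta)=E(x1_GY^\beta)$. Thus $E(x1_Gg)=E(\phi g)$, and
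$$
|E(xg)|\le\{(E\phi^2)^{1/2}+\operatorname{pr}(G^c)^{1/2}\}(Eg^2)^{1/2}. \tag{12}
$$
Monomials supported on $O$ are orthonormal given $\mathcal F$, so
$$
E\phi^2=\sum_{\alpha\in\mathcal A}\mu^{2|\alpha|}Ec_\alpha^2. \tag{13}
$$

We bound this sum by two lemmas, one for small edge sets and one for large ones.

**Lemma 3.** *If $k\ge800s$ and $1\le m\le N/\{2(800s)^2\}$, then*
$$
\sum_{\alpha\in\mathcal A,\ |\alpha|=m}\mu^{2m}\{E(\chi_{e_0}\chi^\alpha)\}^2\le100^{-m}.
$$

**Lemma 4.** *Let $n_1,n_2,k\le N$ and $b,u\ge\ell$. Let $x_1,\dots,x_{n_1},y_1,\dots,y_{n_2}$ be uniform on $\Omega=\mathbb F_2^{2\nu}$ and let $\sigma_1,\dots,\sigma_{n_1}$ be uniform signs, all independent. Put*
$$
a(y)=\sum_i\sigma_i(-1)^{\langle x_i,y\rangle},\qquad W=\frac12\sum_j\{a(y_j)^2-n_1\}.
$$
*Let $B$ be the event that no point occurs more than $b$ times among the $x_i$ or more than $b$ times among the $y_j$. Except with probability $Ce^{-u}$,*
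$$
|W|1_B\lesssim(N^{3/2}\ell+N^2/k)u^{1/2}+Nbu+u^3 .
$$

*Step 2: small edge sets.* Note that $E\chi_{e_0}=0$. In case (i), Lemma 3 covers all $m\le T$ and gives $E\phi^2\le1/99$. By (12), this proves (11).

In case (ii), put $m_0=b/(10\ell)$, which is of order $N/(s^2\ell^3)$ and exceeds $N^{1/4}$. Lemma 3 applies for $m\le m_0$. We have $Ec_\alpha^2\le2\{E(\chi_{e_0}\chi^\alpha)\}^2+2\operatorname{pr}(G^c)$, and there are at most $N^{2m_0}=e^{b/5}$ sets with $|\alpha|\le m_0$. These sets therefore contribute at most
$$
2/99+2e^{b/5}k2^{-b}=2/99+o(1)
$$
to (13).

*Step 3: large edge sets.* The event $G$ does not involve the signs. Hence $c_\alpha=0$ unless every node has even degree in the symmetric difference $\alpha'=\alpha\triangle\{e_0\}$. In that case $|\alpha'|=2q$ for some integer $q$, and $\mu^{2|\alpha|}\le N\mu^{4q}$. If $|\alpha|>m_0$, then $m_0/3\le q\le T$. Also $\chi_{e_0}\chi^\alpha=\chi^{\alpha'}$, and the map $\alpha\mapsto\alpha'$ is injective.

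Call two distinct edges within $O$ that share a node of $J$ a *wedge*. Each such $\alpha'$ is a union of $q$ edge-disjoint wedges, so it arises from at least $q!$ ordered $q$-tuples of wedges. Summing over all tuples only adds nonnegative terms, and therefore
$$
\sum_{\alpha:\,|\alpha'|=2q}c_\alpha^2\le\frac1{q!}\sum_{\omega_1,\dots,\omega_q}E(\chi^{\omega_1}\cdots\chi^{\omega_q}1_G\mid\mathcal F)^2
=\frac1{q!}E\Big\{\Big(\sum_\omega\chi^\omega\tilde\chi^\omega\Big)^q1_G1_{\tilde G}\ \Big|\ \mathcal F\Big\}.
$$
Here tildes refer to an independent resampling of $(w_i,\epsilon_i)$ for $i\in O$.

Given $\mathcal F$, the inner sum is the variable $W$ of Lemma 4, with $x_i=(w_i,\tilde w_i)$ and $\sigma_i=\epsilon_i\tilde\epsilon_i$ for $i\in I\cap O$, and $y_j=(w_j,\tilde w_j)$ for $j\in J\cap O$. Moreover, $G$ implies $B$. Apply the lemma with $u=4q\ell$, and use $|W|\le N^3$ on its exceptional event. Since $q!\ge(q/e)^q$,
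$$
\mu^{4q}\sum_{\alpha:\,|\alpha'|=2q}Ec_\alpha^2\le(C\Delta_q)^q+CN^{-q},
$$
where
$$
\Delta_q=\frac{s^2\ell^{3/2}}{(Nq)^{1/2}}+\frac{s^2\ell^{1/2}}{kq^{1/2}}+\frac{s^2b\ell}{N}+\frac{s^2q^2\ell^3}{N^2}.
$$
For $m_0/3\le q\le T$, the four terms are respectively $O(s^3\ell^3/N)$, $O(\ell^{-3/2})$, $O(1/\ell)$ and $O(s^2T^2\ell^3/N^2)$. By (ii), each is $O(1/\ell)$. The large sets therefore contribute at most $N\sum_{q\ge m_0/3}(2^{-q}+CN^{-q})=o(1)$ to (13). Thus $E\phi^2\le2/99+o(1)$, and (12) gives (11). ∎

*Proof of Lemma 3.* Add the edge $e_0$ to $\alpha$, doubling it if it is already present. This gives a connected multigraph with $m+1$ edges and, say, $v$ nodes. Its cycle space over $\mathbb F_2$ has dimension $n=m+2-v$. Averaging over the signs shows that $E(\chi_{e_0}\chi^\alpha)=0$ unless all degrees are even, and then $n\ge1$.

Suppose that all degrees are even, and let $R$ be the rank over $\mathbb F_2$ of the biadjacency matrix. Each of the $\nu$ coordinates of the vectors $w_i$ contributes a factor $2^{-R}$, so $E(\chi_{e_0}\chi^\alpha)=k^{-R}$.

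The full adjacency matrix $M$ has a kernel of dimension $v-2R$ over $\mathbb F_2$. For $f$ in this kernel, give each edge $ij$ the value $f_i+f_j$. The values at node $i$ sum to $\deg(i)f_i+(Mf)_i=0$, so they form an element of the cycle space. By connectedness, only constant $f$ are mapped to zero. Hence $v-2R\le n+1$, which implies $2R\ge m-2n$. With $k_0=800s\in[1,k]$, it follows that
$$
k^{-2R}\le k_0^{-2R}\le k_0^{2n-m}.
$$

There are $v-2=m-n$ nodes to choose besides those of $e_0$, and then $m$ edges among at most $v^2/4\le m^2$ pairs. The number of sets $\alpha$ with given $m$ and $n$ is therefore at most
$$
\frac{N^{m-n}}{(m-n)!}\,\frac{m^{2m}}{m!}\le N^{m-n}m^n\frac{m^{2m}}{(m!)^2}\le8^mN^{m-n}m^n .
$$
The sum in the lemma is thus at most $(8s/k_0)^m\sum_{n\ge1}(mk_0^2/N)^n\le100^{-m}$. ∎

*Proof of Lemma 4.* Write $\operatorname{av}$ for the average over the $k^2$ points of $\Omega$. Each assertion below holds on $B$, outside an event of probability $O(e^{-u})$. We first establish three properties of the function $a$.

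First, Parseval's identity gives $\operatorname{av}a^2-n_1=\sum_{i\ne l}\sigma_i\sigma_l1\{x_i=x_l\}$. On $B$, the number $Z$ of pairs $i<l$ with $x_i=x_l$ equals $\sum_l\min[b,\#\{i<l:x_i=x_l\}]$. The terms have conditional means at most $N/k^2$, so $Z\le2N^2/k^2+bu$ by (c). The quadratic form has squared Frobenius norm $2Z$ and operator norm at most $b$. Applying (d) conditionally on the $x_i$ gives
$$
|\operatorname{av}a^2-n_1|\lesssim Nu^{1/2}/k+bu. \tag{14}
$$

Second, let $\lambda=3(N\ell)^{1/2}$ and condition on the $x_i$. By Parseval's identity and the bound on multiplicities, the convex function $\sigma\mapsto\{\operatorname{av}(|a|-\lambda)_+^2\}^{1/2}$ is $b^{1/2}$-Lipschitz. Its median is zero, by Hoeffding's inequality and a union bound over $\Omega$. By (e),
$$
\operatorname{av}(a^21\{|a|>2\lambda\})\le4\operatorname{av}(|a|-\lambda)_+^2\lesssim bu. \tag{15}
$$

Third, let $S\subseteq\Omega$ with $|S|\le2u/\ell$, and let $f$ be a unit vector supported on $S$. Then $\sum_yf_ya(y)$ is a sum of $n_1$ independent centred terms of variance one, each bounded by $|S|^{1/2}$. The unit sphere on $S$ has a $1/2$-net of size at most $5^{|S|}$, so the nets for all such $S$ contain $e^{O(u)}$ points in total. By (a) and a union bound, simultaneously for all such $S$,
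$$
\sum_{y\in S}a(y)^2\le C_1(Nu+|S|u^2).
$$
Put $\Theta=(2C_1+36)(u^2+N\ell)$, which exceeds $4\lambda^2$, and let $S_0=\{y:a(y)^2>\Theta\}$. If $S\subseteq S_0$ and $|S|\le2u/\ell$, then $C_1|S|u^2$ is at most half of the left side above. Hence $\Theta|S|\le\sum_Sa^2\le2C_1Nu$, and so $|S|<u/\ell$. Thus $S_0$ has no subset of size $\lceil u/\ell\rceil$, and we may take $S=S_0$ to obtain
$$
\sum_{y\in S_0}a(y)^2\lesssim Nu. \tag{16}
$$

Now write $a^2=f_1+f_2+f_3$ according as $a^2\le4\lambda^2$, $4\lambda^2<a^2\le\Theta$ or $a^2>\Theta$, and condition on $a$. Hoeffding's inequality, (14) and (15) give
$$
\Big|\sum_j\{f_1(y_j)-n_1\}\Big|\lesssim\lambda^2(Nu)^{1/2}+N^2u^{1/2}/k+Nbu .
$$
By (c) and (15), $\sum_jf_2(y_j)\lesssim Nbu+\Theta u\lesssim Nbu+u^3$. By (16) and the bound on the multiplicities of the $y_j$, $\sum_jf_3(y_j)\lesssim Nbu$. Adding the three bounds proves the lemma. ∎

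*Proof of Corollary 1.* We first recall two lower bounds that hold for all estimators, by standard two-point arguments (compare Gao et al., 2015; Klopp et al., 2017).

Let $P_{ij}=p(1+\eta\epsilon_i\epsilon_j)$ with independent uniform signs and $\eta^2=c/d$. This lies in $\mathcal P(K,\rho)$ with the required probability. Given all the other signs, the two values of $\epsilon_i$ yield laws whose divergence is $O(d\eta^2)$. For small $c$, the risk is therefore at least a constant times $1/d$.

Next, fix $\lfloor K/2\rfloor$ classes of nearly equal size, and let the $\theta_{ab}$ $(a\le b)$ be independent and uniform on $\{p(1-\eta),p(1+\eta)\}$, with $\eta^2=c\min\{1,K^2/(Nd)\}$. The two values of any $\theta_{ab}$ yield laws whose divergence is $O(N^2\rho\eta^2/K^2)$. The risk is therefore at least a constant times $\min\{1,K^2/(Nd)\}$.

Finally, put $\psi_1=\min\{K,(N/T)^{1/2}\}$ and $\psi_2=\min(K^{1/2},N^{1/3},N/T)$. We have $\psi(T)\le\psi_1+\min(K^{1/2},N/T)$, and $K^{1/2}>N^{1/3}$ implies $K^{1/2}<K^2/N$. Hence $\psi(T)\le\psi_1+\psi_2+K^2/N$. Let $s=\min\{d/2,\max(c\psi_1,\psi_2/\ell^2)\}$. A lower bound of order $s/d$ follows from Theorem 3 if $s\ge1$, and from the first construction if $s<1$. The larger of this bound and that from the second construction is at least $c\,r(T)/\ell^2$. ∎
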